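\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem*{Que}{Question}
\newtheorem*{Rels}{Related Works}
\newtheorem*{Out}{Outline of the paper}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\thick}{thick}
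\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\mf}{mf}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RB}{\mathbb{R}}
\newcommand{\CB}{\mathbb{C}}
\newcommand{\FB}{\mathbb{F}}
\newcommand{\SG}{\mathfrak{S}}

\title[Disconnectedness for blocks of symmetric groups]{Disconnectedness of derived equivalence classes and stability manifolds of blocks of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Symmetric group, Hecke algebra, perverse equivalence, tilting mutation, Bridgeland stability condition, spherical twist, Seifert manifold.}
\subjclass[2020]{20C30 (primary), 20C08, 20C20, 16E35, 18G80 (secondary).}

\begin{document}

\begin{abstract}
We show that, for all sufficiently large primes $p$, every $p$-block of a symmetric group of weight at least four is derived equivalent to algebras that cannot be reached from it by perverse equivalences or tilting mutations. The derived equivalence class splits into infinitely many classes under these operations, and the Bridgeland stability manifold has infinitely many connected components modulo autoequivalences. The same holds for Hecke algebras of type $A$ and finite general linear groups when the quantum characteristic is large, and, in every positive characteristic, for some metabelian groups with elementary abelian Sylow subgroups.

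The classes are separated by the absolute Galois group of the prime field. We construct them from rigid local systems on Seifert manifolds in $\RB^4$. The associated spherical twists give silting complexes over an incidence algebra, and we lift these to products of four Brauer tree algebras.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $k$ be an algebraic closure of a prime field $k_0$. For a finite-dimensional $k$-algebra $A$, we write $D^b(A)$ for the bounded derived category of finitely generated right $A$-modules.

Chuang and Rouquier \cite{CR08} proved that two $p$-blocks of symmetric groups of the same weight are derived equivalent, and deduced Brou\'e's abelian defect group conjecture for symmetric groups. Their equivalences are composites of \emph{perverse equivalences} \cite{CR}. Most other known equivalences between blocks are obtained in the same way, or by Okuyama's method of composing equivalences given by two-term tilting complexes; see \cite{CrR}. Tilting mutations are a special case of the latter, and Aihara and Iyama \cite{AI} posed the problem of deciding for which algebras mutation is transitive. For symmetric groups, the weakest form of this problem is the following.

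\begin{Que}
Let $A$ be a block of a symmetric group. Can every algebra derived equivalent to $A$ be reached from $A$ by a chain of perverse equivalences and two-term equivalences?
\end{Que}

The answer is yes in weight at most one, since representation-finite symmetric algebras are tilting-connected \cite{Aih}. For general blocks, such chains can already produce infinitely many Morita classes \cite{Ric13}.

There is a Galois-theoretic obstruction to the existence of a chain. Let $\Gamma(A)$ be the group of all $\gamma\in\Gal(k/k_0)$ such that $\md A$ has a $\gamma$-semilinear autoequivalence fixing every simple module up to isomorphism. We call the fixed field
\[
\FB(A)=k^{\Gamma(A)}
\]
the \emph{field of moduli} of $A$. It is a finite extension of $k_0$. Chuang and Kessar \cite{CK} showed that $\Gamma(A)$ is preserved by perverse equivalences. A block of a symmetric group is split over $\FB_p$, so its field of moduli is $\FB_p$.

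In this paper we show that these blocks nevertheless have tilting complexes whose endomorphism algebras have arbitrarily large fields of moduli. The roots of unity that we use do not come from the group. They are monodromy eigenvalues of local systems on a fixed closed $3$-manifold in $\RB^4$.

\subsection{Results}

\begin{thm}[See Section~\ref{sec:blocks}]\label{thm:main}
There is an integer $e_0$, independent of $k$, with the following property. Let $A$ be one of the following algebras:
\begin{enumerate}
\item\label{it:sym} a block of $k\SG_n$ of weight at least four, where $\chr k\geq e_0$;
\item\label{it:hecke} a block of weight at least four of an Iwahori--Hecke algebra of type $A$ over $k$ with quantum characteristic $e\geq e_0$;
\item\label{it:gl} a unipotent block of $k\GL_n(q)$ of weight at least four, where $\chr k=p>0$ does not divide $q$ and the order of $q$ modulo $p$ is at least $e_0$;
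\item\label{it:agl} the group algebra of $\AGL_1(p^n)^4$, where $\chr k=p$ is any prime and $n\geq e_0$.
\end{enumerate}
Then, for every root of unity $\zeta\in k$ of odd order, there is a symmetric algebra $B$ derived equivalent to $A$ with $\zeta\in\FB(B)$.
\end{thm}

In particular, the question has a negative answer for all large primes and all weights $w\geq4$. To state the consequences, recall that the \emph{Morita Frobenius number} $\mf(B)$ of an algebra over $\overline{\FB}_p$ is the least $m\geq1$ such that $B$ is Morita equivalent to its $m$-th Frobenius twist. We write $\Stab(A)$ for the space of Bridgeland stability conditions on $D^b(A)$.

\begin{thm}[See Proposition~\ref{prop:consequences}]\label{thm:cons}
Let $A$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item The algebras derived equivalent to $A$ fall into infinitely many classes under the relation generated by perverse equivalences and two-term equivalences. In particular, there are infinitely many mutation classes of tilting complexes over $A$, even up to autoequivalence.
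\item The group $\Aut D^b(A)$ has infinitely many orbits on the set of connected components of $\Stab(A)$.
\item If $\chr k>0$, the Morita Frobenius number is unbounded on the derived equivalence class of $A$.
\end{enumerate}
\end{thm}

All cases of Theorem~\ref{thm:main} follow from one statement. A \emph{corner} of $A$ is an algebra $fAf$, where $f\in A$ is a nonzero idempotent.

\begin{thm}[See Theorem~\ref{thm:four} and Lemma~\ref{lem:detect}]\label{thm:criterion}
There is an integer $n_0$, independent of $k$, with the following property. Let $A$ be a symmetric algebra having a corner Morita equivalent to
\[
Z_1\otimes Z_2\otimes Z_3\otimes Z_4\otimes E,
\]
where the $Z_i$ are Brauer tree algebras with at least $n_0$ edges and $E$ is any nonzero algebra. Then the conclusion of Theorem~\ref{thm:main} holds for $A$.
\end{thm}

Each factor $Z_i$ accounts for one coordinate axis of $\RB^4$. This is the origin of the bound on the weight.

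\begin{rem}
One can take $e_0=4n_0+6$. The number $n_0$ is determined by the size of cubical models of two explicit Seifert manifolds, and we have not computed it. Our method says nothing about blocks of symmetric groups of weight two or three, or about symmetric groups at small primes. We do not claim that the algebras $B$ are blocks of finite groups, so the results are compatible with the conjectures of Brou\'e and Donovan.
\end{rem}

\begin{Rels}
The idea of separating mutation classes by a symmetry that moves a spherical object is due to Dugas \cite{Dug}. He applied it, with an algebra automorphism, to a family of gentle algebras and their trivial extensions. Chang--Haiden--Schroll \cite{CHS} and Nordskova \cite{Nor} used the same principle for exceptional collections. Nordskova also used it to separate components of stability manifolds of projective varieties. Its version for Galois actions appears in \cite{Nor} and in the work of Ouchi and Yoshida \cite{OY}, and we use it as Lemma~\ref{lem:fixed}.

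In positive characteristic, the degree of $\FB(A)$ is the $\sigma$-Morita Frobenius number of \cite{CK}. That paper points out that no derived equivalent algebras with different Morita Frobenius numbers were known. Eisele and Livesey \cite{EL} constructed blocks with arbitrarily large Morita Frobenius numbers and varying defect groups. In Theorem~\ref{thm:cons}, the derived category is fixed. Stability conditions on Brauer tree algebras are studied in \cite{DS}.

The complexes of Section~\ref{sec:lifting} are truncated projective resolutions. They extend the two-term complexes attached to support $\tau$-tilting pairs \cite{AIR} and are modelled on the iterated Okuyama--Rickard complexes of \cite{Ric13}. See \cite{SZ} for related gluing constructions, and \cite{Eis,Gne} for the reduction of silting complexes modulo regular elements.
\end{Rels}

\begin{Out}
Section~\ref{sec:prelim} collects the results that we quote. In Section~\ref{sec:criteria}, we establish the properties of the field of moduli and deduce Theorem~\ref{thm:cons} from Theorem~\ref{thm:main}. In Section~\ref{sec:lifting}, we lift silting complexes from an idempotent quotient. Section~\ref{sec:seifert} constructs the complexes to be lifted. Theorems~\ref{thm:criterion} and~\ref{thm:main} are proved in Section~\ref{sec:blocks}.
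\end{Out}

\section{Preliminaries}\label{sec:prelim}

Algebras are finite-dimensional over $k$, except those denoted by the letter $\Lambda$. Unadorned tensor products are taken over $k$. Equivalences are $k$-linear unless they are called semilinear. We write $\sigma_{\geq n}$ for the brutal truncation of a complex.

\subsection{Silting complexes}

A complex $T\in K^b(\proj\Lambda)$ is \emph{presilting} if $\Hom(T,T[j])=0$ for $j>0$. It is \emph{silting} if moreover $\thick T=K^b(\proj\Lambda)$, and \emph{tilting} if in addition $\Hom(T,T[j])=0$ for $j<0$. An algebra is derived equivalent to the endomorphism algebra of any tilting complex over it \cite{Ric89a}. A \emph{two-term equivalence} is one given by a tilting complex concentrated in two adjacent degrees. The inverse of a two-term equivalence is again two-term.

We use the following facts.
\begin{enumerate}
\item[(S1)] Every silting complex over a symmetric algebra is tilting \cite[Example~2.8]{AI}. Derived equivalences preserve symmetric algebras and are compatible with tensor products \cite{Ric91}.
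\item[(S2)] A presilting complex over $A$ in degrees $-1$ and $0$ is determined by its class in $K_0(\proj A)$ \cite[Theorem~5.5]{AIR}.
\item[(S3)] Let $P\in K^b(\proj A)$ be presilting. The quotient functor induces a bijection from the silting subcategories of $K^b(\proj A)$ containing $P$ to the silting subcategories of $K^b(\proj A)/\thick P$ \cite[Theorem~3.7]{IY}. Every silting subcategory of $K^b(\proj A)$ is of the form $\add T$ \cite[Proposition~2.20]{AI}.
\item[(S4)] If $M$ is a silting complex over $A$ in degrees $[-d,0]$, there are triangles
\[
R_i\longrightarrow M_i\longrightarrow R_{i+1}\longrightarrow R_i[1]\qquad(0\leq i\leq d)
\]
with $R_0=A$, $M_i\in\add M$ and $R_{d+1}=0$. They are obtained by taking minimal left $\add M$-approximations; see \cite[Section~2]{AI}.
\end{enumerate}

We also use a standard construction. Let $M$ be a bounded complex of $\Lambda$-modules, and choose a projective resolution $P(M^i)\to M^i$ of each term. Iterated mapping cones give a projective resolution $P\to M$ with
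\begin{equation}\label{eq:total}
P^n=\bigoplus_{i+j=n}P(M^i)^j,
\end{equation}
which restricts to the augmentation on each $P(M^i)^0$.

\subsection{Stability conditions}

Let $\Stab(A)$ be the space of stability conditions on $D^b(A)$ with the support property for $K_0(\md A)$. It is Hausdorff, and the central charge map $\Stab(A)\to\Hom(K_0(\md A),\CB)$ is a local homeomorphism \cite{Bri}. Let $\tau_A$ be the stability condition with heart $\md A$ in which every simple module has central charge $\sqrt{-1}$. We denote its connected component by $\Stab^\dagger(A)$.

\begin{lem}[{\cite[Lemma~2.1]{Nor}, \cite[Lemma~2.1]{OY}}]\label{lem:fixed}
Let $g$ be a semilinear autoequivalence of $\md A$ fixing every simple module up to isomorphism. Then $g$ fixes $\Stab^\dagger(A)$ pointwise.
\end{lem}
\begin{proof}
The cited statements concern varieties, but the proof is the same. The functor $g$ acts on $\Stab(A)$ by a homeomorphism that preserves central charges and fixes $\tau_A$. Its fixed locus is closed because $\Stab(A)$ is Hausdorff. It is open because the central charge map is locally injective.
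\end{proof}

\subsection{Brauer tree algebras}\label{subsec:brauer}

Consider a finite tree with at least two edges and a cyclic ordering of the edges at each vertex. Form the quiver whose vertices are the edges of the tree. For each edge $a$ and each end $v$ of $a$, it has an arrow $\alpha_{v,a}$ from $a$ to the successor of $a$ at $v$. This arrow is a loop if $v$ is a leaf. Paths are written from left to right.

Let $\Lambda$ be the path algebra modulo the relations $\alpha_{v,a}\alpha_{v',b}=0$ for $v\neq v'$. The projective module $\epsilon_a\Lambda$ has a basis consisting of the idempotent $\epsilon_a$ and the paths of positive length that start at $a$ and turn around one of its two ends.

Let $c_{v,a}$ be the path that starts at $a$ and turns once around $v$. Give the vertices signs $s_v=\pm1$ so that adjacent vertices have opposite signs, and put
\[
t=\sum_{v,a}s_v\,c_{v,a}\in\Lambda.
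\]
The element $t$ commutes with all arrows and idempotents. Multiplication by $t$ sends the basis of paths to a linearly independent set. Thus $t$ is a central non-zero-divisor. The quotient $\Lambda/t\Lambda$ is the Brauer tree algebra of the tree, without exceptional vertex, in its usual presentation.

By \cite[Theorem~4.2]{Ric89b}, Brauer tree algebras with the same number of edges and the same exceptional multiplicity are derived equivalent.

\section{Criteria for disconnectedness}\label{sec:criteria}

\subsection{Fields of moduli}

The group $\Gamma(A)$ is a Morita invariant. Suppose that $A$ is basic, with a complete set of primitive orthogonal idempotents $\epsilon_1,\dots,\epsilon_s$. An autoequivalence fixes the simple modules if and only if it fixes their projective covers. Hence $\gamma\in\Gamma(A)$ if and only if $A$ has a $\gamma$-semilinear ring automorphism fixing every $\epsilon_i$. Since $A$ and the $\epsilon_i$ are defined over a finite extension of $k_0$, the extension $\FB(A)/k_0$ is finite.

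\begin{lem}\label{lem:monotone}
\begin{enumerate}
\item For an idempotent $f\in A$, the fields $\FB(fAf)$ and $\FB(A/AfA)$ are contained in $\FB(A)$.
\item Let $C$ be a basic algebra with $\epsilon_iC\epsilon_i=k$ for all $i$, and let $E$ be a local algebra. Then $\FB(C)\subset\FB(C\otimes E)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), we may assume that $A$ is basic and that $f$ is a sum of some of the $\epsilon_i$. An automorphism fixing the $\epsilon_i$ then induces such automorphisms of $fAf$ and $A/AfA$.

For (2), the ideal $C\otimes\rad E$ is generated by the radicals of the algebras $\epsilon_i(C\otimes E)\epsilon_i$. It is therefore preserved by every automorphism fixing the $\epsilon_i$, and the quotient by it is $C$.
\end{proof}

\begin{prop}\label{prop:invariance}
Let $\Phi\colon D^b(A)\to D^b(B)$ be an equivalence. Suppose that $\Phi$ is perverse, or that $\Phi$ is two-term, or that $\Phi(\Stab^\dagger(A))=\Stab^\dagger(B)$. Then $\FB(A)=\FB(B)$.
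\end{prop}
\begin{proof}
The perverse case is \cite[Proposition~4]{CK}. In the other cases, it suffices by symmetry to prove $\Gamma(A)\subset\Gamma(B)$. Let $g$ be a $\gamma$-semilinear autoequivalence of $\md A$ fixing the simple modules. It acts trivially on $K_0(\md A)$ and on $K_0(\proj A)$.

We claim that $g$ preserves the heart $\mathcal H=\Phi^{-1}(\md B)$. If $\Phi$ is given by a two-term tilting complex $T$, then $gT\cong T$ by (S2), and $\mathcal H$ consists of the objects $X$ with $\Hom(T,X[j])=0$ for $j\neq0$. In the last case, $g$ fixes $\Phi^{-1}(\tau_B)$ by Lemma~\ref{lem:fixed}, and $\mathcal H$ is the heart of this stability condition. This proves the claim.

The simple objects of $\mathcal H$ have distinct classes in $K_0(\md A)$, so $g$ fixes each of them. Thus $\gamma\in\Gamma(B)$.
\end{proof}

\subsection{Algebras detecting a root of unity}

\begin{dfn}
An algebra $A$ \emph{detects} $\zeta\in k$ if there is a silting complex $T$ over $A$ with $\zeta\in\FB(\End T)$.
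\end{dfn}

\begin{lem}\label{lem:detect}
\begin{enumerate}
\item Detecting $\zeta$ is invariant under derived equivalence.
\item If a corner of $A$ detects $\zeta$, then so does $A$.
\item If a symmetric algebra $A$ detects $\zeta$, then $A$ is derived equivalent to a symmetric algebra $B$ with $\zeta\in\FB(B)$.
\end{enumerate}
\end{lem}
\begin{proof}
A derived equivalence restricts to an equivalence of the categories of perfect complexes, which gives (1). Part (3) follows from (S1).

For (2), identify $K^b(\proj fAf)$ with $\thick(fA)\subset K^b(\proj A)$, and let $P$ be a silting object of this subcategory. By (S3) applied to $fA$, the category
\[
K^b(\proj A)/\thick(fA)=K^b(\proj A)/\thick P
\]
has a silting subcategory. By (S3) applied to $P$, there is a silting complex $T$ over $A$ with $P$ as a direct summand. Then $\End P$ is a corner of $\End T$, and Lemma~\ref{lem:monotone} applies.
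\end{proof}

\begin{prop}\label{prop:consequences}
Let $A$ be a symmetric algebra that detects every root of unity of odd order in $k$. Then the conclusions of Theorem~\ref{thm:cons} hold for $A$.
\end{prop}
\begin{proof}
A finite extension of $k_0$ contains only finitely many roots of unity. By Lemma~\ref{lem:detect}(3), there are therefore equivalences $\Phi_i\colon D^b(A)\to D^b(B_i)$, for $i\geq1$, such that the fields $\FB(B_i)$ are pairwise distinct.

Assertion (1) follows from Proposition~\ref{prop:invariance}, since the endomorphism algebras of a tilting complex and of its mutation are related by a two-term equivalence.

For (2), put $\Sigma_i=\Phi_i^{-1}(\Stab^\dagger(B_i))$. If an autoequivalence $\Psi$ sends $\Sigma_i$ to $\Sigma_j$, then Proposition~\ref{prop:invariance} applies to $\Phi_j\Psi\Phi_i^{-1}$ and gives $i=j$.

For (3), let $s$ be the number of simple $A$-modules, which is also the number of simple $B_i$-modules. The $s!$-th power of any semilinear autoequivalence of $\md B_i$ fixes all simple modules. Hence $[\FB(B_i):\FB_p]\leq s!\,\mf(B_i)$, and the left-hand side is unbounded.
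\end{proof}

\section{Lifting silting complexes}\label{sec:lifting}

\begin{dfn}\label{dfn:deep}
Let $\Lambda$ be a $k$-algebra and $f\in\Lambda$ an idempotent such that $Q=\Lambda/\Lambda f\Lambda$ is finite-dimensional. Let $N\geq1$. We say that $(\Lambda,f)$ is \emph{$N$-stratifying} if every indecomposable projective $Q$-module $R$ has a resolution $P\to R$ by finitely generated projective $\Lambda$-modules with
\[
P^{-1},\dots,P^{-N}\in\add f\Lambda.
\]
\end{dfn}

This is a form of the conditions on idempotent ideals studied in \cite{APT}. Since $f\Lambda\otimes_\Lambda Q=0$, it implies that $P^0\otimes_\Lambda Q\to R$ is an isomorphism.

\begin{prop}\label{prop:lift}
Let $(\Lambda,f)$ be $N$-stratifying, and let $M$ be a silting complex over $Q$ in degrees $[-d,0]$, where $N>2d$. Then there is a silting complex $T=X\oplus f\Lambda[N]$ over $\Lambda$ such that $T\otimes_\Lambda Q\cong M$ and the functor $-\otimes_\Lambda Q$ induces an isomorphism
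\[
\End(T)/(\eta)\cong\End(M).
\]
Here $\eta$ is the projection of $T$ onto $f\Lambda[N]$.
\end{prop}
\begin{proof}
Resolve the terms of $M$ as in Definition~\ref{dfn:deep}, and form the resolution $P\to M$ of \eqref{eq:total}. We do this separately for each indecomposable summand of $M$. Put $X=\sigma_{\geq-N}P$. Then $X^{-n}\in\add f\Lambda$ for $n>d$, and $X\otimes_\Lambda Q\to M$ is an isomorphism. With $H=H^{-N}(X)$, there is a triangle
\begin{equation}\label{eq:triangle}
H[N]\longrightarrow X\longrightarrow M\longrightarrow H[N+1]
\end{equation}
in the derived category $D(\Lambda)$ of all $\Lambda$-modules.

Let $Y\in K^b(\proj\Lambda)$ be concentrated in degrees $\geq-N$. Then $\Hom(Y,H[N+j])=0$ for $j>0$. By \eqref{eq:triangle}, the map
\begin{equation}\label{eq:compare}
\Hom_\Lambda(Y,X[j])\longrightarrow\Hom_\Lambda(Y,M[j])=\Hom_Q(Y\otimes_\Lambda Q,M[j])
\end{equation}
is bijective for $j>0$ and surjective for $j=0$.

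\emph{Step 1: $T$ is presilting.} Taking $Y=T$ in \eqref{eq:compare} gives $\Hom(T,X[j])=0$ for $j>0$. Also $\Hom(T,f\Lambda[N+j])=0$ for $j>0$, for degree reasons.

\emph{Step 2: the endomorphism algebra.} By \eqref{eq:compare}, the homomorphism $\End(T)\to\End(M)$ is surjective, and it kills $\eta$. An endomorphism of $X$ in its kernel factors through $H[N]$, by \eqref{eq:triangle}. Every morphism $X\to H[N]$ factors through the projection $X\to X^{-N}[N]$, and $X^{-N}\in\add f\Lambda$. Hence the kernel is $(\eta)$.

\emph{Step 3: if $Y\in K^b(\proj\Lambda)$ and $Y\otimes_\Lambda Q\cong0$, then $Y\in\thick f\Lambda$.} By adjunction, $\Hom(Y,V[j])=0$ for all $Q$-modules $V$ and all $j$. Let $C\in D(\Lambda)$ satisfy $H^*(C)f=0$. The group $\Hom(Y,C)$ depends only on a bounded truncation of $C$, and this truncation is an iterated extension of shifts of $Q$-modules. Thus $\Hom(Y,C)=0$. By Bousfield localization, $Y$ lies in the localizing subcategory generated by $f\Lambda$. Since $Y$ is compact, it lies in $\thick f\Lambda$ by \cite[Lemma~2.2]{Nee}.

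\emph{Step 4: $T$ generates.} Take triangles $R_i\to M_i\to R_{i+1}$ over $Q$ as in (S4). We construct complexes $Y_0,\dots,Y_{d+1}\in K^b(\proj\Lambda)$ in degrees $[-N,0]$ such that
\[
Y_i\otimes_\Lambda Q\cong R_i,\qquad Y_i^{-n}\in\add f\Lambda\quad\text{for }n>d+i.
\]
Put $Y_0=\Lambda$, and suppose that $Y_i$ is given for some $i\leq d$. Let $X_i\in\add X$ be the complex corresponding to $M_i$. By \eqref{eq:compare}, the morphism $R_i\to M_i$ lifts to a morphism $Y_i\to X_i$. The cone $C_i$ of this lift lies in degrees $[-N-1,0]$. Its term of degree $-N-1$ is $Y_i^{-N}$, which belongs to $\add f\Lambda$ because $N>d+i$. Hence $Y_{i+1}=\sigma_{\geq-N}C_i$ has the required properties, and
\[
Y_i\in\thick(T\oplus Y_{i+1}).
\]
By Step~3, $Y_{d+1}\in\thick T$. Descending induction gives $\Lambda=Y_0\in\thick T$.
\end{proof}

The next lemma is well known; compare \cite{Eis,Gne}.

\begin{lem}\label{lem:reduce}
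Let $t\in\Lambda$ be a central non-zero-divisor and $T$ a silting complex over $\Lambda$. Then $T/tT$ is a silting complex over $\Lambda/t\Lambda$ with endomorphism algebra $\End(T)/(t)$.
\end{lem}
\begin{proof}
Let $\mathcal E$ be the endomorphism complex of $T$. Multiplication by $t$ is injective on $\mathcal E$, and $\mathcal E/t\mathcal E$ is the endomorphism complex of $T/tT$. Since $H^{>0}(\mathcal E)=0$, the long exact sequence gives $H^{>0}(\mathcal E/t\mathcal E)=0$ and $H^0(\mathcal E/t\mathcal E)=H^0(\mathcal E)/(t)$. Finally, $\Lambda\in\thick T$ implies $\Lambda/t\Lambda\in\thick(T/tT)$.
\end{proof}

\section{Spherical objects from Seifert manifolds}\label{sec:seifert}

\subsection{Rigid local systems}

\begin{setup}\label{setup:seifert}
Put $r=4$ if $\chr k=3$, and $r=3$ otherwise, so that $r$ is invertible in $k$. Let $S$ be the Seifert manifold over $S^2$ with invariants $(r,1),(r,-1),(r,1)$. It is the double cover of $S^3$ branched along the pretzel link $P(r,-r,r)$, and it embeds smoothly in $\RB^4$ by \cite[Theorem~1.5]{Don}; see also \cite{CH}. Its fundamental group is
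\[
\pi=\langle x,y,z,h\mid h\text{ central},\ x^r=y^{-r}=z^r=h,\ xyz=1\rangle,
\]
and $H_1(S,\ZZ)$ has order $r^2$. Fix a root of unity $\zeta\in k$ of odd order $\ell$.
\end{setup}

\begin{lem}\label{lem:rigid}
There is a representation $\rho\colon\pi\to\GL_\ell(k)$ with the following properties:
\begin{enumerate}
\item $H^i(S,\End\rho)$ is one-dimensional for $i=0,3$ and zero otherwise;
\item some commutator in $\pi$ acts by the scalar $\zeta^2$.
\end{enumerate}
\end{lem}
\begin{proof}
We use the finite Heisenberg group. Let $\mu_r\subset\CB$ be the group of $r$-th roots of unity. The ring $R=\ZZ[\mu_r]$ is a lattice of rank two, and we compute determinants in a fixed $\ZZ$-basis. Let $V$ be the algebra with basis $\theta_u$, for $u\in R/\ell R$, and product
\[
\theta_u\theta_v=\zeta^{\det(u,v)}\theta_{u+v}.
\]
We have $\theta_u\theta_v\theta_u^{-1}=\zeta^{2\det(u,v)}\theta_v$. Since $\zeta^2$ has order $\ell$, the algebra $V$ is the algebra of $\ell\times\ell$ matrices.

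The group $\overline\Delta=R\rtimes\mu_r$ acts on $V$ by algebra automorphisms: $u\in R$ acts by conjugation with $\theta_u$, and $\omega\in\mu_r$ sends $\theta_v$ to $\theta_{\omega v}$. This group is the Euclidean triangle group of type $(3,3,3)$ if $r=3$, and of type $(4,4,2)$ if $r=4$. It is therefore a quotient of the triangle group $\Delta=\pi/\langle h\rangle$ of type $(r,r,r)$. The kernel of $\Delta\to\overline\Delta$ is trivial if $r=3$, and is generated by involutions if $r=4$.

We obtain a homomorphism $\pi\to\Aut(V)=\PGL_\ell(k)$. The obstruction to lifting it to $\GL_\ell(k)$ lies in
\[
H^2(\pi,k^\times)\subset H^2(S,k^\times)=\Hom(H_2(S,\ZZ),k^\times)=0.
\]
Let $\rho$ be a lift, so that $\End\rho=V$. Take two elements of $\pi$ mapping to the chosen basis $u,v$ of $R$. They act by scalar multiples of $\theta_u$ and $\theta_v$, so their commutator acts by $\zeta^2$. This proves (2).

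Write $V=k\oplus V_0$, where $V_0$ is spanned by the $\theta_v$ with $v\neq0$. As a representation of $R\cong\ZZ^2$, the space $V_0$ is a sum of nontrivial characters, so $H^*(R,V_0)=0$. Since $r$ is invertible in $k$, we get $H^*(\overline\Delta,V_0)=0$. There is no nonzero homomorphism from the kernel of $\Delta\to\overline\Delta$ to $V_0$. By inflation and restriction, $H^1(\Delta,V_0)=0$. Since $h$ is central and $V_0^\Delta=0$, a second application gives $H^1(\pi,V_0)=0$.

Moreover, $H^1(\pi,k)=0$ because $H_1(S,\ZZ)$ has order $r^2$. Thus $H^0(S,V)=k$ and $H^1(S,V)=0$. The local system $V$ is self-dual, so Poincar\'e duality gives (1).
\end{proof}

\subsection{A cubical model}

Subdivide $\RB^4$ into unit cubes with vertices in $\ZZ^4$. We replace $S$ by a subcomplex of this subdivision. Approximation by overlapping cubes is a familiar device in shape reconstruction \cite{AL}. We include a proof of the statement that we need.

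\begin{lem}\label{lem:cubical}
There are a finite subcomplex $Y\subset\RB^4$ which is a closed connected oriented $3$-manifold, and a map $\varphi\colon Y\to S$, such that $\varphi$ is surjective on fundamental groups and induces isomorphisms on cohomology with coefficients in any local system on $S$.
\end{lem}
\begin{proof}
Let $\delta$ be the signed distance from $S\subset\RB^4$, negative on the bounded side, and let $n=(n_1,\dots,n_4)$ be its gradient. After a dilation, we may assume that $\delta$ is smooth on $\{|\delta|<5\}$, and that $\|n(y)-n(y')\|<1/10$ whenever $y,y'$ lie in this set and $\|y-y'\|\leq2$. Put
\[
K=\bigcup_{x\in\ZZ^4,\ \delta(x)\leq0}\bigl(x+[-\tfrac23,\tfrac23]^4\bigr),\qquad Y=\partial K.
\]
Then $\{\delta\leq-1\}\subset K\subset\{\delta\leq4/3\}$. Hence $Y$ lies in the interior of $U=\{|\delta|\leq2\}$. A final dilation by $3$ makes $Y$ a subcomplex.

We first show that $Y$ is a manifold. Let $y\in Y$. Put $s_i=1$ if $y_i\in\ZZ+\frac23$, and $s_i=-1$ otherwise. The sets $\ZZ+\frac23$ and $\ZZ-\frac23$ are disjoint. So each of the defining cubes that contains $y$ coincides near $y$ with
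\[
\{y'\mid s_i(y'_i-y_i)\leq0\text{ for }i\in J\}
\]
for some nonempty $J\subset\{1,\dots,4\}$. Near $y$, we therefore have $K=\{g\leq0\}$, where
\[
g(y')=\min_J\max_{i\in J}s_i(y'_i-y_i).
\]
With $s=(s_1,\dots,s_4)$, this function satisfies $g(y'+\lambda s)=g(y')+\lambda$ for $\lambda\in\RB$. Thus $K$ is locally the region below the graph of a piecewise linear function, and $Y$ is a closed oriented $3$-manifold.

Next we define $\varphi$. Choose a smooth, odd, nondecreasing function $\psi$ that vanishes on $[0,1/4]$ and equals $1$ on $[1/2,\infty)$. Put $\xi=(\psi(n_1),\dots,\psi(n_4))$. Since $\max_i|n_i|\geq1/2$, we have $\xi\cdot n\geq1/2$. Each flow line of $\xi$ in $U$ therefore runs from $\delta=-2$ to $\delta=2$ and meets $S$ once. Let $\varphi\colon Y\to S$ be the projection along flow lines.

We claim that $K\cap U$ is preserved by the backward flow in $U$. Let $y\in K\cap U$, and write $y=x+u$ with $x\in\ZZ^4$, $\delta(x)\leq0$ and $u\in[-\frac23,\frac23]^4$. Let $I$ be the set of indices with $|n_i(y)|>1/5$, and let $\kappa_i$ be the sign of $n_i(y)$ for $i\in I$.

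Suppose that $u_i=-\frac23\kappa_i$ for some $i\in I$. Subtracting $\kappa_i$ from the $i$-th coordinate of $x$ changes $u_i$ to $\frac13\kappa_i$. It also decreases $\delta(x)$, because $n_i$ has sign $\kappa_i$ on the segment traversed. We may thus assume that $u_i\neq-\frac23\kappa_i$ for all $i\in I$.

Near $y$, we have $\xi_i=0$ for $i\notin I$ and $\kappa_i\xi_i\geq0$ for $i\in I$. So the backward flow from $y$ stays in $x+[-\frac23,\frac23]^4$ for a short time. Since $K$ is closed, the claim follows.

Consequently, $U\setminus K$ and its closure are preserved by the forward flow in $U$. Each flow line meets $K$ and the closure of $U\setminus K$ in two nonempty closed intervals that cover it. Their intersection is a fiber of $\varphi$. Hence every fiber of $\varphi$ is a point or a compact interval.

The assertion on cohomology now follows from proper base change. Moreover, the pullback to $Y$ of the universal cover of $S$ is connected, since it maps properly onto that cover with connected fibers. Thus $Y$ is connected and $\varphi$ is surjective on fundamental groups.
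\end{proof}

Choose a vertex $v$ of $Y$ with maximal first coordinate. Let $z$ be the edge joining $v$ to $v'=v+(1,0,0,0)$, and let $Y^+$ be the union of $Y$ and this closed edge. After a translation, $Y^+$ is a subcomplex of $[0,m]^4$. We fix one integer $m$ that works for both values of $r$. \emph{It depends neither on $k$ nor on $\zeta$.}

\subsection{Spherical twists over incidence algebras}

For a finite poset $X$, we identify right modules over the incidence algebra $kX$ with functors from $X$ to finite-dimensional vector spaces. The indecomposable projective $P_x$ is the constant functor $k$ on $\{y\geq x\}$, extended by zero, and $\Hom(P_x,L)=L_x$. The indecomposable injective $I_x$ is the constant functor on $\{y\leq x\}$. The algebra $kX$ has finite global dimension, and the Serre functor $\nu$ of $D^b(kX)$ sends $P_x$ to $I_x$.

Let $X$ and $X^+=X\cup\{z,v'\}$ be the posets of cells of $Y$ and $Y^+$, ordered by the face relation. A local system on $Y$ is a $kX$-module all of whose structure maps are invertible. Let $L$ be the local system $\varphi^*\rho$.

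\begin{lem}\label{lem:spherical}
The module $L$ has projective dimension at most $3$ and is $3$-spherical. That is, $\nu L\cong L[3]$ and $\Ext^*(L,L)\cong k\oplus k[-3]$.
\end{lem}
\begin{proof}
Put $C^{-i}=\bigoplus_{\dim x=i}L_x\otimes P_x$ for $0\leq i\leq3$. Define a differential using the incidence numbers, the inverses of the structure maps of $L$, and the inclusions $P_x\subset P_{x'}$ for $x'<x$. The value of $C$ at a cell $y$ is the cellular chain complex of the closed cell $y$, tensored with $L_y$. Hence $C$ is a projective resolution of $L$.

The complex $\Hom(C,L)$ is the cellular cochain complex of $Y$ with coefficients in $\End L$. So Lemmas~\ref{lem:rigid} and~\ref{lem:cubical} give $\Ext^*(L,L)\cong k\oplus k[-3]$.

The terms of $\nu C$ are $\bigoplus_{\dim x=i}L_x\otimes I_x$. Its value at $y$ is the cellular chain complex of $Y$ relative to the complement of the open star of $y$, tensored with $L_y$. This chain complex computes the local homology of $Y$ at an interior point of $y$. The local homology is spanned by the fundamental class, and the structure maps preserve this class. Thus $\nu L\cong L[3]$.
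\end{proof}

\begin{prop}\label{prop:gadget}
There is a silting complex $M$ over $kX^+$ in degrees $[-3,0]$ such that $\End(M)$ has a basic corner $C$ with $\epsilon_iC\epsilon_i=k$ for all $i$ and $\zeta\in\FB(C)$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:spherical} and \cite[Proposition~2.10]{ST}, there is an autoequivalence $T_L$ of $D^b(kX)$ with functorial triangles
\[
\RHom(L,P)\otimes L\longrightarrow P\longrightarrow T_L(P).
\]
Serre duality gives $\RHom(L,P_x)\cong L_x^*[-3]$. Hence $T_L(P_x)$ is represented by a complex of projectives in degrees $[-1,2]$, and
\begin{equation}\label{eq:H2}
H^2(T_L(P_x))\cong L_x^*\otimes L
\end{equation}
naturally in $P_x$; compare \cite[Section~3]{Dug}.

The algebra $kX$ is a corner of $kX^+$. Let $\iota\colon K^b(\proj kX)\to K^b(\proj kX^+)$ be the corresponding fully faithful functor. It sends $P_x$ to the projective $kX^+$-module $P_x^+$. Put
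\[
M_x=\iota T_L(P_x)[2],\qquad M=P_z^+\oplus P_{v'}^+\oplus\bigoplus_{x\in X}M_x.
\]
This complex lies in degrees $[-3,0]$. The $M_x$ generate the image of $\iota$, so $M$ generates $K^b(\proj kX^+)$. For $j>0$, we have $\Hom(M_y,M_x[j])=\Hom(P_y,P_x[j])=0$, and $\Hom(P_z^+\oplus P_{v'}^+,M[j])=0$ for degree reasons. Finally, $\Hom(P_x^+,P_z^+\oplus P_{v'}^+)=0$ for $x\in X$, so there are no nonzero morphisms from $M_x$ to any shift of $P_z^+\oplus P_{v'}^+$. Thus $M$ is silting.

Let $C$ be the endomorphism algebra of $P_z^+\oplus\bigoplus_xM_x$. These summands are pairwise non-isomorphic, and each has endomorphism algebra $k$. For $x\leq y$ in $X$, the space $\Hom(M_y,M_x)$ is spanned by the image $m_{xy}$ of the inclusion $P_y\subset P_x$. These elements satisfy $m_{xy}m_{yy'}=m_{xy'}$.

The only element of $X$ below $z$ is $v$, and $v$ is minimal. Hence $\Hom(P_z^+,\iota P)\cong\Hom(P_v,P)$, naturally in the projective $kX$-module $P$. By \eqref{eq:H2},
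\[
V_x:=\Hom(P_z^+,M_x)\cong L_x^*\otimes L_v.
\]
Under these isomorphisms, composition with $m_{xy}$ is the transpose of $L_x\to L_y$, tensored with the identity. So the spaces $V_x$ and the invertible maps $m_{xy}\colon V_y\to V_x$ form a local system on $Y$, namely a direct sum of copies of the dual of $L$. Let $\mu$ be its monodromy representation on $V_v$. By Lemmas~\ref{lem:rigid} and~\ref{lem:cubical}, there is a commutator $c\in\pi_1(Y,v)$ such that $\mu(c)$ is the scalar $\zeta^{-2}$.

Now let $\gamma\in\Gamma(C)$, and let $g$ be a $\gamma$-semilinear automorphism of $C$ fixing the projections onto the summands. Then $g(m_{xy})=\lambda_{xy}m_{xy}$ for some $\lambda_{xy}\in k^\times$ with $\lambda_{xy}\lambda_{yy'}=\lambda_{xy'}$. These scalars define a character $\lambda\colon\pi_1(Y,v)\to k^\times$. The automorphism $g$ restricts to $\gamma$-semilinear bijections $g_x\colon V_x\to V_x$ satisfying $g_x\circ m_{xy}=\lambda_{xy}\,m_{xy}\circ g_y$. Composing these relations along $c$, we obtain
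\[
g_v\circ\mu(c)=\lambda(c)\,\mu(c)\circ g_v.
\]
Since $c$ is a commutator, $\lambda(c)=1$. Hence $\gamma(\zeta^{-2})=\zeta^{-2}$. As $\zeta$ has odd order, $\gamma$ fixes $\zeta$. Therefore $\zeta\in\FB(C)$.
\end{proof}

\section{Blocks via Brauer trees}\label{sec:blocks}

\subsection{Products of four Brauer tree algebras}

Let $F$ be the poset of cells of the interval $[0,m]$, subdivided at the integers. Then $kF$ is the path algebra of the quiver
\[
a_0\longrightarrow a_1\longleftarrow a_2\longrightarrow\cdots\longleftarrow a_{2m}.
\]
The poset of cells of $[0,m]^4$ is $F^4$. Its incidence algebra is $(kF)^{\otimes4}$, and $X^+$ is a downward closed subset of $F^4$.

\begin{setup}\label{setup:tree}
Take a path with consecutive edges $a_0,\dots,a_{2m}$, called the \emph{spine}. At each of its $2m+2$ vertices, attach a path with at least $7$ edges, called a \emph{leg}. At each trivalent vertex, choose the cyclic ordering in which the even-numbered spine edge is followed by the odd-numbered one. Such trees exist with any number of edges that is at least
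\[
(2m+1)+7(2m+2)=16m+15.
\]
Let $\Lambda$ and $t$ be as in Section~\ref{subsec:brauer}, and let $f$ be the sum of the idempotents of the edges in the legs. Then $\Lambda/\Lambda f\Lambda=kF$. Every vertex of the tree lies on a leg, so $t\in\Lambda f\Lambda$.
\end{setup}

\begin{lem}\label{lem:walk}
In Setup~\ref{setup:tree}, for each spine edge $a$, the module $\epsilon_a\,kF$ has a resolution by finitely generated projective $\Lambda$-modules with $\epsilon_a\Lambda$ in degree $0$ and with terms in $\add f\Lambda$ in degrees $-1,\dots,-7$.
\end{lem}
\begin{proof}
This is Green's walk around the tree \cite{Gre}. Let $q$ be a path of positive length that turns around a vertex $u$ and ends at the edge $b$. Let $u'$ be the other end of $b$. Left multiplication by $q$ gives an exact sequence
\begin{equation}\label{eq:walk}
0\longrightarrow\alpha_{u',b}\Lambda\longrightarrow\epsilon_b\Lambda\longrightarrow q\Lambda\longrightarrow0.
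\end{equation}
Its first term is again generated by a path of positive length. Iterating, we get a resolution of $q\Lambda$ by modules of the form $\epsilon_{b'}\Lambda$.

The kernel of $\epsilon_a\Lambda\to\epsilon_a\,kF$ is $q_1\Lambda\oplus q_2\Lambda$. Here $q_i$ is the shortest path around the $i$-th end of $a$ that goes from $a$ to the first edge of the leg at that end. Let $b_1,b_2,\dots$ be the edges of this leg, in order. By \eqref{eq:walk}, the first seven terms of the resolution of $q_i\Lambda$ are $\epsilon_{b_1}\Lambda,\dots,\epsilon_{b_7}\Lambda$.
\end{proof}

\begin{thm}\label{thm:four}
Put $n_0=16m+16$. Let $Z_1,\dots,Z_4$ be Brauer tree algebras with at least $n_0$ edges, and let $E$ be a nonzero algebra. Then $Z_1\otimes\dots\otimes Z_4\otimes E$ detects every root of unity $\zeta\in k$ of odd order.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:detect} and (S1), we may replace each factor by a derived equivalent algebra or by a corner. We may thus assume that $E$ is local. Each $Z_i$ is derived equivalent to the algebra of a line whose exceptional vertex, if any, is at one end. Omitting the edge at that end gives a corner which is the algebra of a line with at least $16m+15$ edges and no exceptional vertex. This corner is derived equivalent to the algebra of a tree as in Setup~\ref{setup:tree}. So we may assume that $Z_i=\Lambda_i/t_i\Lambda_i$, with $\Lambda_i$ and $t_i$ as in that setup.

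Put $\Lambda=\Lambda_1\otimes\dots\otimes\Lambda_4$. Each $x\in F^4$ determines an idempotent $\epsilon_x\in\Lambda$. Let
\[
f=1-\sum_{x\in X^+}\epsilon_x.
\]
The algebra $\Lambda/\Lambda f\Lambda$ is the quotient of $kF^4$ by the idempotents outside $X^+$. Since $X^+$ is downward closed, this quotient is $kX^+$.

We claim that $(\Lambda,f)$ is $7$-stratifying. For $y\in F^4$, the tensor product of four resolutions from Lemma~\ref{lem:walk} is a $\Lambda$-resolution of $\epsilon_y\,kF^4$. Its term of degree $0$ is $\epsilon_y\Lambda$. Its terms of degrees $-1,\dots,-7$ lie in $\add f\Lambda$, since each of their summands has a tensor factor belonging to a leg.

For $x\in X^+$, the kernel of $\epsilon_x\,kF^4\to\epsilon_x\,kX^+$ is supported on the upward closed set $F^4\setminus X^+$. Hence $\epsilon_x\,kX^+$ has a finite projective resolution over $kF^4$ whose terms of negative degree are sums of modules $\epsilon_y\,kF^4$ with $y\notin X^+$. For such $y$, we have $\epsilon_y\Lambda\in\add f\Lambda$. Applying \eqref{eq:total} to this resolution proves the claim.

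Let $M$ and $C$ be as in Proposition~\ref{prop:gadget}. Proposition~\ref{prop:lift}, with $d=3$ and $N=7$, gives a silting complex $T$ over $\Lambda$ and an idempotent $\eta\in\End(T)$ with $\End(T)/(\eta)\cong\End(M)$.

Each $t_i$ is a central non-zero-divisor of $\Lambda/(t_1,\dots,t_{i-1})$. Four applications of Lemma~\ref{lem:reduce} give a silting complex $\overline T$ over $Z_1\otimes\dots\otimes Z_4$ with
\[
\End(\overline T)=\End(T)/(t_1,\dots,t_4).
\]
The $t_i$ vanish in $kX^+$, so $\End(\overline T)/(\eta)\cong\End(M)$.

Finally, $\overline T\otimes E$ is a silting complex over $Z_1\otimes\dots\otimes Z_4\otimes E$ with endomorphism algebra $\End(\overline T)\otimes E$. By Lemma~\ref{lem:monotone},
\[
\zeta\in\FB(C)\subset\FB(C\otimes E)\subset\FB(\End(M)\otimes E)\subset\FB(\End(\overline T)\otimes E).\qedhere
\]
\end{proof}

Together with Lemma~\ref{lem:detect}, this proves Theorem~\ref{thm:criterion}. From now on, put $e_0=4n_0+6$.

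\subsection{Symmetric groups and Hecke algebras}

Let $\mathcal H_n$ be the Iwahori--Hecke algebra of $\SG_n$ over $k$ with parameter $q\in k^\times$. Its \emph{quantum characteristic} $e$ is the least positive integer with $1+q+\dots+q^{e-1}=0$. For $q=1$, we have $\mathcal H_n=k\SG_n$ and $e=\chr k$. The blocks of $\mathcal H_n$ are symmetric algebras. They are labelled by pairs consisting of an $e$-core $\kappa$ and a weight $w$ with $|\kappa|+ew=n$. For fixed $k$ and $q$, we use the following results.
\begin{enumerate}
\item[(H1)] Any two blocks of the same weight are derived equivalent \cite[Section~7]{CR08}.
\item[(H2)] For each $w\geq1$, there is a block of weight $w$ having a corner Morita equivalent to $B_1\wr\SG_w$, where $B_1$ is the block of weight one of $\mathcal H_e$ \cite[Theorem~1.1]{Evs}.
\item[(H3)] The basic algebra $Z$ of $B_1$ is the Brauer tree algebra of a line with $e-1$ edges and no exceptional vertex. This classical fact is also the weight one case of the main theorem of \cite{EK}.
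\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main} in cases \eqref{it:sym}--\eqref{it:gl}]
Case \eqref{it:sym} is a special case of \eqref{it:hecke}. Let $e\geq e_0$ and $w\geq4$. The algebra $Z\wr\SG_w$ is a corner of $B_1\wr\SG_w$. By (H1), (H2) and Lemma~\ref{lem:detect}, it suffices to show that $Z\wr\SG_w$ detects $\zeta$.

The line has $e-1\geq4n_0+5$ edges. Choose five intervals in it, separated from each other by at least one edge, such that the first four have $n_0$ edges and the fifth has one edge. Let $f_1,\dots,f_5\in Z$ be the corresponding idempotents. Then $f_iZf_j=0$ for $i\neq j$. For $i\leq4$, the corner $Z_i=f_iZf_i$ is the Brauer tree algebra of a line with $n_0$ edges. Put
\[
f=f_1\otimes f_2\otimes f_3\otimes f_4\otimes f_5^{\otimes(w-4)}\in Z^{\otimes w}.
\]
For $g\in\SG_w$, the space $fZ^{\otimes w}gf$ vanishes unless $g$ fixes $1,2,3,4$. Therefore
\[
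f(Z\wr\SG_w)f\cong Z_1\otimes Z_2\otimes Z_3\otimes Z_4\otimes(f_5Zf_5\wr\SG_{w-4}).
\]
This algebra detects $\zeta$ by Theorem~\ref{thm:four}, and hence so does $Z\wr\SG_w$.

In case \eqref{it:gl}, let $e$ be the order of $q$ modulo $p$. Since $e>1$, a Borel subgroup of $\GL_n(q)$ has order prime to $p$. Let $f$ be its averaging idempotent. Then $f\,k\GL_n(q)f\cong\mathcal H_n$, with quantum characteristic $e$. The unipotent blocks of $\GL_n(q)$ are also labelled by $e$-cores and weights \cite{FS}, and the corner cut out by $f$ in such a block is the block of $\mathcal H_n$ with the same label. The assertion follows from case \eqref{it:hecke} and Lemma~\ref{lem:detect}.
\end{proof}

\subsection{Examples in any positive characteristic}

The Brauer tree of a $p$-block has at most $p-1$ edges. However, large Brauer trees occur as corners of group algebras for every prime.

\begin{lem}\label{lem:agl}
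Let $\chr k=p>0$ and $n\geq2$. Put $G=\AGL_1(p^n)=\FB_{p^n}\rtimes\FB_{p^n}^\times$. Then the Brauer tree algebra of a star with $n$ edges and no exceptional vertex is a corner of $kG$.
\end{lem}
\begin{proof}
Let $P=\FB_{p^n}$ be the translation subgroup and $J$ the radical of $kP$. Fix a field embedding $\chi\colon\FB_{p^n}\to k$. The representation $J/J^2\cong P\otimes_{\FB_p}k$ of $\FB_{p^n}^\times$ is the sum of the characters $\chi^{p^i}$ for $0\leq i<n$. Lifting eigenvectors to eigenvectors $x_i\in J$, we obtain
\[
kP=k[x_0,\dots,x_{n-1}]/(x_0^p,\dots,x_{n-1}^p).
\]
Index the primitive idempotents $\epsilon_u$ of $k\FB_{p^n}^\times$ by $u\in\ZZ/(p^n-1)$ so that $\epsilon_ux_i=x_i\epsilon_{u+p^i}$. Then $\epsilon_u\,kG\,\epsilon_{u'}$ has a basis consisting of the elements $\epsilon_u\prod_ix_i^{a_i}$ with $0\leq a_i<p$ and $\sum_ia_ip^i\equiv u'-u$. By uniqueness of expansions in base $p$, its dimension is $1$ if $u\neq u'$ and $2$ if $u=u'$.

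Put $u_j=p^j-1$ for $j\in\ZZ/n$, and let $f=\sum_j\epsilon_{u_j}$. The element $y_j=\epsilon_{u_j}x_j^{p-1}$ lies in $\epsilon_{u_j}\,kG\,\epsilon_{u_{j+1}}$. A product $y_jy_{j+1}\cdots y_{j+l-1}$ is nonzero if and only if $l\leq n$. By the dimension count, these products and the $\epsilon_{u_j}$ span $f\,kG\,f$. Hence $f\,kG\,f$ is the path algebra of an oriented $n$-cycle modulo the paths of length $n+1$. This is the algebra of the star.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} in case \eqref{it:agl}]
By Lemma~\ref{lem:agl}, the symmetric algebra $k[G^4]=(kG)^{\otimes4}$ has a corner which is a tensor product of four Brauer tree algebras with $n\geq n_0$ edges. Theorem~\ref{thm:criterion} applies.
\end{proof}

In all four cases, we have shown that $A$ detects every root of unity of odd order. Theorem~\ref{thm:cons} therefore follows from Proposition~\ref{prop:consequences}.

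\end{document}
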